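\documentclass{article}
\usepackage{amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{Convergence in law of the maximum of two dimensional Ginzburg-Landau fields with non-convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the centered maximum of a two dimensional Ginzburg-Landau field converges in law to a randomly shifted Gumbel distribution, for two large classes of potentials that need not be convex. The first contains the uniformly convex potentials with H\"older second derivative and is closed under changes of temperature. The second consists of Gaussian mixtures, outside a set of parameters of Hausdorff dimension zero.
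\end{abstract}

\section{Introduction}

Consider an even potential $V\in C^2(\R)$ whose second derivative is uniformly H\"older continuous. The customary hypothesis on $V$ is uniform convexity,
\begin{equation}\label{convex}
0<c_-\le V''(x)\le c_+<\infty .
\end{equation}
Our main result holds under the weaker hypothesis
\begin{equation}\label{sub}
0<c_-\le V''(x)+\frac{V'(x)}{x}\le c_+<\infty ,\qquad x\ne0,
\end{equation}
which says that the radial function $V(|\cdot|)$ is uniformly subharmonic in the plane. Examples are $x^2/2+A\log(1+x^2)$ for every $A>0$, where $\inf V''=1-A/4$, and the dipole gas potential $x^2/2+z(1-\cos x)$ for $0\le z\le1.9$, which is not convex when $z>1$. If $V$ satisfies \eqref{sub} then so do its positive multiples, so there is no restriction on the temperature.

For a finite $Q\subset\Z^2$, let $E(Q)$ be the set of edges with at least one endpoint in $Q$. Functions on $Q$ are extended by zero. Put $D=(-1,1)^2$ and $D_N=ND\cap\Z^2$. The Ginzburg-Landau field $\phi$ on $D_N$ has the law
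\begin{equation}\label{GL}
d\mu_N\propto\exp\Big[-\sum_{e\in E(D_N)}V(\nabla\phi(e))\Big]\prod_{x\in D_N}d\phi(x),
\end{equation}
and we are interested in $M_N=\max_{x\in D_N}\phi(x)$.

When $V$ is quadratic, $\phi$ is the discrete Gaussian free field (DGFF). Its centered maximum converges in law \cite{BDZ}, and its extremes are governed by a random measure $Z$ on $D$ with $0<Z(D)<\infty$, a version of the critical multiplicative chaos \cite{BL18,BL20}. Under \eqref{convex}, linear statistics of $\phi$ have Gaussian limits \cite{NS,GOS,M}. Belius and Wu \cite{BW} found the leading order of $M_N$, and Wu and Zeitouni \cite{WZ} obtained tightness along a subsequence. Schweiger, Wu and Zeitouni \cite{SWZ} then proved tightness around an explicit centering when $V''$ is Lipschitz, and conjectured convergence in law \cite[Conjecture 1.2]{SWZ}.

Without convexity, Gaussian scaling limits are known in perturbative regimes (see \cite{CD,AKM} and the account in \cite{BCS}) and, in infinite volume, for mixtures of quadratic \cite{BS} or of convex \cite{BCS} potentials. Such models can have several phases \cite{BK}, and the lack of control on finite volume measures is pointed out in \cite{BCS}. We know of no earlier result that identifies even the leading order of $M_N$ for a non-convex potential.

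\begin{theorem}\label{main}
Assume \eqref{sub}. There are constants $g,c_*\in(0,\infty)$, depending on $V$, such that with $\alpha=2/\sqrt g$ and
\[
m_N=2\sqrt g\log N-\tfrac34\sqrt g\log\log N
\]
we have, for all $t\in\R$,
\[
\lim_{N\to\infty}\PP(M_N-m_N\le t)=\E\exp\big(-c_*Z(D)e^{-\alpha t}\big).
\]
More generally, for every continuous $f:\bar D\to\R$,
\begin{equation}\label{limit}
\lim_{N\to\infty}\PP\Big(\max_{x\in D_N}\big[\phi(x)+f(x/N)\big]\le m_N\Big)=\E\exp\Big(-c_*\int_De^{\alpha f}dZ\Big).
\end{equation}
\end{theorem}

The special case \eqref{convex} settles the conjecture of \cite{SWZ}. Our second result covers the potentials of Biskup and Spohn \cite{BS}, including those that violate \eqref{sub}.

\begin{theorem}\label{main2}
Let $\rho$ be a probability measure with compact support in $(0,\infty)$, and let
\[
V_h(x)=-\log\int e^{-\omega x^2/2}e^{h\omega}\rho(d\omega),\qquad h\in\R .
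\]
The conclusion of Theorem \ref{main} holds for $V_h$, for all $h$ outside a set of Hausdorff dimension zero.
\end{theorem}

When $\rho$ has two atoms this is the model of Biskup and Koteck\'y \cite{BK}, which can have a first order transition in $h$. Our argument applies wherever the pressure is H\"older differentiable, see \eqref{regular}. We prove nothing at the remaining values of $h$.

The proof has three parts. First, following \cite{BK,BS,BCS}, we view $\phi$ as a field with random convex potentials. We show that these potentials depend weakly on boundary conditions. Under \eqref{sub} we deduce this from the logarithmic Brunn-Minkowski inequality, whose proof appeared in the recent preprint \cite{OA}. Neither the convex case nor Theorem \ref{main2} uses that inequality.

Second, we drive the Langevin dynamics of $\phi$ and of a DGFF $\psi$ by the same noise, and show that $\phi-\psi$ is a rapidly convergent sum of local terms. Couplings through a common noise go back to \cite{FS}, and were combined with quantitative homogenization in \cite{AD}.

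Third, we transfer the description \cite{BL18} of the extremes of $\psi$ to $\phi$. Bauerschmidt and Hofstetter \cite{BH} used a coupling for this purpose in the sine-Gordon model, where the difference field is macroscopically continuous. Here it fluctuates on the lattice scale, and we control it at the high points of $\psi$ by means of the low temperature Gibbs measure of $\psi$. For Gaussian fields in random environments, a different approach is developed in \cite{SZ}.

\section{Preliminaries}

Constants $c,C>0$ may depend on the potential and change from line to line. A \emph{box} is a product of two finite intervals of $\Z$, and $Q_R(x)=(x+(-R,R)^2)\cap\Z^2$. An \emph{$\ell$-block} is a translate of $U_\ell=(0,\ell)^2\cap\Z^2$. The blocks $U_\ell+\ell z$, $z\in\Z^2$, form the \emph{$\ell$-grid}. Their edge sets are disjoint, and cover all edges except those on the grid lines. We write $\nabla\cdot a\nabla u(x)=\sum_{y\sim x}a(xy)(u(y)-u(x))$ and $\Delta=\nabla\cdot\nabla$.

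\subsection{Mixtures of convex potentials}

We call $V$ a \emph{mixture} if
\[
e^{-V(s)}=\int_\Omega e^{-W_\omega(s)}\rho(d\omega),
\]
where $\rho$ is a finite measure on an interval $\Omega$ of \emph{labels}, each $W_\omega$ is even with $W_\omega(0)=0$, and for some $\lambda,\Lambda>0$ and $\kappa\in(0,1]$,
\[
\lambda\le W_\omega''\le\Lambda,\qquad|W_\omega''(s)-W_\omega''(s')|\le\Lambda|s-s'|^\kappa .
\]
We also require the pseudometric $d(\omega,\omega')=\|W_\omega''-W_{\omega'}''\|_\infty$ to be continuous.

Given labels $\omega=(\omega_e)_{e\in E(Q)}$, let $\mu_Q^\omega$ be the Gibbs measure on $Q$ with potential $W_{\omega_e}$ on the edge $e$, and let $\cZ_Q(\omega)$ be its partition function. Put
\[
\nu_Q(d\omega)\propto\cZ_Q(\omega)\prod_{e\in E(Q)}\rho(d\omega_e).
\]
Then $\mu_N$ is the average of $\mu_{D_N}^\omega$ over $\omega\sim\nu_{D_N}$. The next lemma is a form of the Brascamp-Lieb inequality \cite{BrL}.

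\begin{lemma}\label{BL}
Let $x\in Q$ and $G=(-\Delta_Q)^{-1}(x,x)$, with zero boundary condition. For all $\omega$ and $u\ge0$,
\begin{equation}\label{pin}
\mu_Q^\omega(|\phi(x)|>u)\le2e^{-\lambda u^2/2G},\qquad
\sqrt{\frac{\lambda}{2\pi G}}\le\frac{\cZ_{Q\setminus\{x\}}(\omega)}{\cZ_Q(\omega)}\le\sqrt{\frac{\Lambda}{2\pi G}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $e^{-v(s)}$ be the density of $\phi(x)$. It is even, and the ratio in \eqref{pin} equals $e^{-v(0)}$. So it suffices to show $\lambda/G\le v''\le\Lambda/G$. Write $\phi=\phi'+sh$, where $\phi'(x)=0$, $h(x)=1$ and $h$ is harmonic in $Q\setminus\{x\}$. Then $\nabla\phi'$ is orthogonal to $\nabla h$, and $\sum(\nabla h)^2=1/G$. The Hamiltonian minus $\lambda s^2/2G$ is therefore convex in $(\phi',s)$, and Pr\'ekopa's theorem gives the lower bound. The upper bound follows by differentiating twice under the integral and dropping the variance term.
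\end{proof}

For laws $\nu,\nu'$ of labels on the same edges, let $\mathcal T(\nu,\nu')$ be the infimum of $\E\sum_ed(\omega_e,\omega'_e)$ over couplings. We call the mixture \emph{stable} if there is $\eta\in(0,1/2]$ such that, for every box $Q$, every $\ell$-block $U\subset Q$ and every value of the labels outside $E(U)$,
\begin{equation}\label{stable}
\mathcal T\big(\nu_Q(\,\cdot\mid\omega_e,\ e\notin E(U)),\ \nu_U\big)\le C\ell^{2-\eta}.
\end{equation}
This is a quantitative form of Ornstein's very weak Bernoulli property. Under \eqref{convex}, $V$ is a stable mixture with a single label.

\begin{lemma}\label{blocks}
Assume \eqref{stable}. Let $U^1,\dots,U^m\subset Q$ be $\ell$-blocks with disjoint edge sets. One can couple $\omega\sim\nu_Q$ with labels $\omega'$ that are independent between blocks and have law $\nu_{U^j}$ on $E(U^j)$, so that $\mathcal C=\sum_j\sum_{e\in E(U^j)}d(\omega_e,\omega'_e)$ satisfies
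\[
\E\,\mathcal C\le Cm\ell^{2-\eta},\qquad\PP(\mathcal C>Cm\ell^{2-\eta}+u)\le e^{-cu^2/m\ell^4}.
\]
\end{lemma}

\begin{proof}
Reveal the blocks in order. Given the past, the law of $\omega$ on $E(U^j)$ is an average of the conditional laws in \eqref{stable}. It can therefore be coupled with $\nu_{U^j}$ at an expected cost of at most $C\ell^{2-\eta}$. Each block costs at most $C\ell^2$, and Azuma's inequality applies.
\end{proof}

\subsection{The Langevin dynamics}

Let $B_t(x)$, $t\in\R$, $x\in\Z^2$, be independent two-sided Brownian motions, independent of the labels. For a box $Q$, let $\phi^Q$ be the stationary solution of
\begin{equation}\label{SDE}
d\phi_t(x)=\sum_{y\sim x}W'_{\omega_{xy}}(\phi_t(y)-\phi_t(x))\,dt+\sqrt2\,dB_t(x),\qquad x\in Q,
\end{equation}
with $\phi_t=0$ outside $Q$. The difference $w$ of two solutions solves $\partial_tw=\nabla\cdot a\nabla w$ with $\lambda\le a\le\Lambda$, so it decays exponentially. Hence $\phi^Q$ is a function of the labels in $E(Q)$ and the Brownian increments in $Q$. Given $\omega$, the field $\phi^Q_t$ has law $\mu_Q^\omega$.

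Apply Lemma \ref{BL} at integer times and Gr\"onwall's inequality between them. If $Q$ has diameter at most $L$, where $L\ge2$, this gives
\begin{equation}\label{sup}
\PP\Big(\sup_{-L^2\le t\le0}\|\phi_t^Q\|_\infty>u\ \Big|\ \omega\Big)\le CL^4e^{-cu^2/\log L}.
\end{equation}

For a constant $\bar a\in[\lambda,\Lambda]$, chosen in Lemma \ref{B}, let $\psi^Q$ be defined like $\phi^Q$, with the same noise and with the potential $\bar as^2/2$ on every edge. It is independent of the labels and also satisfies \eqref{sup}.

\subsection{Parabolic regularity}

Let $a(t,e)\in[\lambda,\Lambda]$ be measurable, and put $C_r=(t-r^2,t]\times(x+[-r,r]^2)$. We use the discrete versions of the Nash and Meyers estimates; see \cite[Appendix B]{GOS} and \cite[Section 2.4]{AD}.

\begin{theorem}\label{nash}
There are $\gamma\in(0,1)$, $q>2$ and $C$, depending only on $\lambda,\Lambda$, such that if $\partial_tu=\nabla\cdot a\nabla u$ in $C_R$, then
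\[
\osc_{C_r}u\le C(r/R)^\gamma\osc_{C_R}u,\qquad1\le r\le R.
\]
Moreover, the normalized $L^q$ norm of $\nabla u$ on $C_{R/2}$ is at most $C$ times its normalized $L^2$ norm on $C_R$.
\end{theorem}

Suppose instead that $u$ vanishes outside a box containing $x$, and solves the equation only at those points of $C_R$ that lie in the box. Odd reflection in the sides of the box then gives
\begin{equation}\label{nashb}
\osc_{C_r}u\le C(r/R)^\gamma\sup_{C_R}|u| .
\end{equation}

\subsection{Extremes of the DGFF}

The field $\psi=\psi_0^{D_N}$ is a DGFF with covariance $(-\bar a\Delta_{D_N})^{-1}$. Set $g=1/(2\pi\bar a)$, define $\alpha$ and $m_N$ as in Theorem \ref{main}, and put
\[
\beta=2\alpha,\qquad S_N=\sum_{x\in D_N}e^{\beta(\psi(x)-m_N)},\qquad\cL_s=\{x\in D_N:\psi(x)\ge m_N-s\}.
\]
We call $x$ a \emph{peak} if it maximizes $\psi$ within distance $\sqrt N$. The \emph{shape} at $x$ is $\sigma^x=(\psi(x)-\psi(x+z))_{z\in\Z^2}$.

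\begin{theorem}[\cite{BDZ,DZ,BL18}]\label{DGFF}
For each fixed $s$ the following hold.
\begin{enumerate}
\item[(a)] The sequences $\max\psi-m_N$ and $S_N$ are tight.
\item[(b)] For deterministic $A\subset D_N$, $\PP(\cL_s\cap A\ne\emptyset)\le C_s(|A|/N^2)^{1/2}$.
\item[(c)] The probability that $\cL_s$ contains two points at a distance in $[r,N/r]$ tends to $0$ as $N\to\infty$ and then $r\to\infty$.
\item[(d)] The triples $(x/N,\psi(x)-m_N,\sigma^x)$, where $x$ ranges over the peaks in $\cL_s$, converge in law to a Cox process with intensity
\[
c_0Z(dy)\otimes1_{\{h\ge-s\}}e^{-\alpha h}dh\otimes\mathcal D(d\sigma).
\]
Here $c_0>0$ is a constant and $\mathcal D$ is a deterministic probability measure on $[0,\infty)^{\Z^2}$.
\end{enumerate}
\end{theorem}

Parts (a) and (d) are contained in \cite[Theorems 2.1 and 2.6]{BL18}. Part (b) is \cite[Lemma 3.8]{BDZ}, and part (c) is \cite[Theorem 1.1]{DZ}.

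\section{The coupling and proof of Theorems \ref{main} and \ref{main2}}

Both theorems follow from the next two statements.

\begin{theorem}\label{general}
The conclusion of Theorem \ref{main} holds for every stable mixture.
\end{theorem}

\begin{lemma}\label{A}
(i) Every potential satisfying \eqref{sub} is a stable mixture.
(ii) The potential $V_h$ of Theorem \ref{main2} is a stable mixture for all $h$ outside a set of Hausdorff dimension zero.
\end{lemma}

Fix a stable mixture and sample $\omega\sim\nu_{D_N}$. Then $\phi=\phi_0^{D_N}$ has law $\mu_N$. Put $\chi=\phi-\psi$ and, for $k\ge0$ and $x\in D_N$,
\[
\chi_k(x)=\phi_0^Q(x)-\psi_0^Q(x),\qquad\text{where }Q=D_N\cap Q_{2^k}(x).
\]
Let $I_0=\chi_0$ and $I_k=\chi_k-\chi_{k-1}$, so that $\chi=\sum_kI_k$. The variable $I_k(x)$ depends only on the labels and the Brownian motions in $Q_{2^k}(x)$.

\begin{lemma}\label{B}
There are $\bar a\in[\lambda,\Lambda]$ and $c_1>0$ such that for every $A<\infty$,
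\[
\sup_{N,k,x}\E\exp\big(A2^{c_1k}|I_k(x)|\big)<\infty .
\]
\end{lemma}

In particular, $\phi(x)-\psi(x)$ has all exponential moments bounded uniformly in $N$ and $x$. This identifies $g$ as the limit of $\Var\phi(0)/\log N$. Lemmas \ref{A} and \ref{B} are proved in Sections \ref{secA} and \ref{secB}.

We need to control $\chi$ at the high points of $\psi$. The tool for this is the Gibbs measure
\[
\pi(x)=S_N^{-1}e^{\beta(\psi(x)-m_N)},\qquad x\in D_N .
\]

\begin{lemma}\label{gibbs}
Let $x,y\in D_N$ and $R\ge2$. Let $Y\ge0$ be a function of the Brownian motions in $Q_R(x)$ and of variables independent of $B$. Then
\[
\E[\pi(x)Y]\le R^C\|Y\|_{L^2}\,\E\pi(x),\qquad\E\big[\pi(x)|\Delta\psi(y)|\big]\le C\,\E\pi(x).
\]
\end{lemma}

\begin{proof}
Suppose that $\psi=\psi'+\psi''$, with $(\psi'',Y)$ independent of $\psi'$. Let $\Theta=\|\psi''\|_\infty$ and let $\pi'$ be the Gibbs measure of $\psi'$. Then $e^{-2\beta\Theta}\pi'\le\pi\le e^{2\beta\Theta}\pi'$. By independence,
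\[
\E[\pi(x)Y]\le\E\pi'(x)\,\E[e^{2\beta\Theta}Y],\qquad\E\pi'(x)\le\frac{\E\pi(x)}{\E e^{-2\beta\Theta}}.
\]
The Jensen and Cauchy-Schwarz inequalities now give
\begin{equation}\label{resample}
\E[\pi(x)Y]\le\E e^{4\beta\Theta}\,\|Y\|_{L^2}\,\E\pi(x).
\end{equation}

For the second claim, take $\psi''=-\frac14\Delta\psi(y)1_{\{y\}}$. By the Markov property it is independent of $\psi-\psi''$, and its variance at $y$ is $1/4\bar a$.

For the first claim, let $p^N_t$ be the kernel of $e^{t\bar a\Delta}$ with zero boundary condition in $D_N$, so that
\begin{equation}\label{OU}
\psi(y)=\sqrt2\int_{-\infty}^0\sum_zp^N_{-t}(y,z)\,dB_t(z).
\end{equation}
Let $\psi''$ be the contribution of $z\in Q_R(x)$. We have $p^N_t(y,z)\le C/(1+t+|y-z|^2)$. Hence $\Var\psi''(y)\le C\log R$ for all $y$, and $\Var\psi''(y)\le CR^2/|y-x|^2\le C/|y-x|$ when $|y-x|\ge4R^2$. It follows that
\[
\E e^{4\beta\Theta}\le e^{4\beta}+\sum_y\E\big[e^{4\beta|\psi''(y)|};|\psi''(y)|>1\big]\le R^C,
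\]
and we conclude by \eqref{resample}.
\end{proof}

Since $\pi\ge e^{-\beta s}/S_N$ on $\cL_s$, any variables $Y_x\ge0$ satisfy
\begin{equation}\label{use}
\max_{x\in\cL_s}Y_x\le e^{\beta s}S_N\sum_x\pi(x)Y_x .
\end{equation}
As $S_N$ is tight, errors with a small expected $\pi$-average are uniformly small on $\cL_s$, with high probability.

\medskip
\begin{proof}[Proof of Theorem \ref{general}]
For a field $\chi'$ on $D_N$ write
\[
M_f(\chi')=\max_{x\in D_N}\big[\psi(x)+\chi'(x)+f(x/N)\big]-m_N.
\]
We need the limit of $\PP(M_f(\chi)\le0)$.

\emph{Step 1: a uniform bound.} Take $A=2\beta\sum_k2^{-c_1k}$. By Lemmas \ref{B} and \ref{gibbs}, for $C_1$ large enough the variable
\[
\Xi=\sum_{k\ge0}2^{-C_1k}\sum_x\pi(x)\exp\big(A2^{c_1k}|I_k(x)|\big)\ge1
\]
has a mean that is bounded in $N$. Put
\[
H(x)=\beta^{-1}\log(\Xi/\pi(x))=m_N-\psi(x)+\beta^{-1}\log(\Xi S_N)\ge0.
\]
Bounding a single term of the sum by $\Xi$ gives $A2^{c_1k}|I_k(x)|\le\beta H(x)+C_1k$. Thus, simultaneously for all $x$,
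\begin{equation}\label{tail}
|\chi(x)|\le\tfrac12H(x)+C,\qquad|\chi(x)-\chi_K(x)|\le C2^{-c_1K/2}(H(x)+1).
\end{equation}
The first bound implies
\begin{equation}\label{low}
\psi(x)+|\chi(x)|-m_N\le-\tfrac12(m_N-\psi(x))+(2\beta)^{-1}\log(\Xi S_N)+C.
\end{equation}
Together with \eqref{tail} at the maximizer of $\psi$, this shows that $M_f(\chi)$ is tight.

Now fix $T\ge1$ and $\varepsilon>0$, and consider $\|f\|_\infty\le T$. We make finitely many modifications. For large $N$, each of them changes $M_f$ by at most $\varepsilon$, outside an event of probability at most $\varepsilon$. Their parameters are chosen in order and depend on neither $f$ nor $N$.

\emph{Step 2: truncation.} By \eqref{low}, points outside $\cL_{s_0}$ do not compete for the maximum when $s_0$ is large, even if $\chi$ is replaced there by $|\chi|$. By \eqref{tail}, $\max_{\cL_{s_0}}|\chi|$ is tight. We may therefore truncate $\chi$ to an interval $[-b,b]$. All later versions of $\chi$ are truncated to the same interval.

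Choose $s\ge b+T$ so large that $\max\psi-m_N>-s+2b+2T$ with high probability. On this event only the values on $\cL_s$ matter. By Theorem \ref{DGFF}(b) we may also restrict attention to the \emph{bulk}, the set of points at distance at least $\varepsilon'N$ from the boundary, for a small $\varepsilon'$.

\emph{Step 3: localization.} By \eqref{tail} we may replace $\chi$ by $\chi_K$, with $K$ large. Next, replace the two stationary solutions that define $\chi_K(x)$ by their Euler schemes, started from zero at a large negative time and run with a small step. The $L^2$ error is as small as we wish, uniformly in the labels. By Lemma \ref{gibbs} and \eqref{use}, this replacement is allowed.

In the bulk, our field now has the form $\Phi(\xi^x,\omega^x)$. Here $\xi^x$ is a finite vector of Brownian increments in $Q_{2^K}(x)$, $\omega^x$ lists the labels in $E(Q_{2^K}(x))$, and $\Phi$ depends on neither $x$ nor $N$. The function $\Phi$ is Lipschitz in $\xi$, uniformly in the labels. Since $|W'_\omega(u)-W'_{\omega'}(u)|\le d(\omega,\omega')|u|$, it also satisfies, for fixed labels,
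\begin{equation}\label{lip}
\|\Phi(\xi,\omega)-\Phi(\xi,\omega')\|_{L^2}\le C_\Phi\sum_ed(\omega_e,\omega'_e).
\end{equation}

\emph{Step 4: independent labels.} Call the blocks of the $\lfloor N^{1/4}\rfloor$-grid \emph{large blocks}. In each large block contained in $D_N$, shift the $\ell$-grid by an independent uniform vector, and keep the $\ell$-blocks that fit inside. Given the shifts, apply Lemma \ref{blocks} to all of these $\ell$-blocks, and give $\omega'$ a fixed value on the remaining edges. Then $(\omega,\omega')$ is independent of $B$, and
\[
\E\sum_{e\in E(D_N)}d(\omega_e,\omega'_e)\le CN^2\big(\ell^{-\eta}+\ell N^{-1/4}\big).
\]
Fix a small $\tau$ and then a large $\ell$. With high probability, the points $x$ for which the sum of $d(\omega_e,\omega'_e)$ over $E(Q_{2^K}(x))$ exceeds $\tau$ have small density. This set is independent of $\psi$, so $\cL_s$ avoids it with high probability, by Theorem \ref{DGFF}(b). At the other points we use \eqref{lip}, Lemma \ref{gibbs} and \eqref{use}. We may thus replace $\omega$ by $\omega'$.

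The labels $\omega'$ in distinct large blocks are independent. Thanks to the random shifts, their law in a window of fixed size around $x$ is the same for all $N$ large and all bulk points $x$ at distance at least $N^{1/8}$ from the sides of the large blocks.

\emph{Step 5: regression on $\psi$.} Let $c_N(x,y)=\Cov(\xi^x,\psi(y))$. Since $\psi$ has precision matrix $-\bar a\Delta_{D_N}$,
\[
\xi^x=-\bar a\sum_{y\in D_N}c_N(x,y)\Delta\psi(y)+\tilde\xi^x,
\]
where $\tilde\xi$ is a centered Gaussian field independent of $\psi$. By \eqref{OU}, the entries of $c_N$ are integrals of $\sqrt2p^N_t$ over bounded time intervals. Hence $c_N(x,x+\cdot)$ converges in $\ell^1(\Z^2)$ to its whole-plane analogue $c_\infty$, uniformly in the bulk. It follows that
\[
\Cov(\tilde\xi^x,\tilde\xi^{x'})=\Cov(\xi^x,\xi^{x'})+\bar a\sum_yc_N(x,y)\otimes\Delta c_N(x',\cdot)(y)
\]
is, up to a uniform $o(1)$ in the bulk, a fixed function of $x'-x$ that vanishes at infinity.

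By the second bound in Lemma \ref{gibbs} and by \eqref{use}, we may replace $c_N(x,y)$ in the formula for $\xi^x$ by $c_\infty(y-x)1_{\{|y-x|\le r'\}}$, with $r'$ large. We arrive at a field $\hat\chi$ with $|\hat\chi|\le b$. Its value at a bulk point $x$ is a fixed function of $\tilde\xi^x$, of the labels $\omega'$ near $x$, and of finitely many coordinates of $\sigma^x$. This function is Lipschitz in $(\tilde\xi^x,\sigma^x)$, uniformly in the labels. The pair $(\tilde\xi,\omega')$ is independent of $\psi$.

\emph{Step 6: the limit.} By Theorem \ref{DGFF}(c), for $r$ large, with high probability every point of $\cL_s$ is within distance $r$ of a peak in $\cL_s$. Using the continuity of $f$, we may therefore replace $M_f(\hat\chi)$ by
\[
\hat M_f=\max_i\big[\psi(x_i)-m_N+f(x_i/N)+\zeta_i\big],\qquad\zeta_i=\max_{|z|\le r}\big[\hat\chi(x_i+z)-\sigma^{x_i}(z)\big],
\]
where the $x_i$ are the peaks in $\cL_s$. Note that $|\zeta_i|\le b$.

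The peaks are at mutual distances at least $\sqrt N$. By Theorem \ref{DGFF}(b), with probability tending to one they are at distance at least $N^{1/8}$ from the sides of the large blocks. Conditionally on $\psi$, the values of $(\tilde\xi,\omega')$ around distinct peaks are therefore asymptotically independent, with a common fixed law. By Theorem \ref{DGFF}(d), in the limit the $\zeta_i$ are i.i.d.\ copies of a bounded variable $\zeta$, independent of the positions and the heights. Since $s\ge b+T$, we obtain
\[
\PP(\hat M_f\le0)\to\E\exp\Big(-c_0\int_DZ(dy)\,\E\int_{-f(y)-\zeta}^\infty e^{-\alpha h}dh\Big)=F(\hat c,f),
\]
where $\hat c=c_0\alpha^{-1}\E e^{\alpha\zeta}$ and $F(c,f)=\E\exp(-c\int e^{\alpha f}dZ)$.

We have shown that for each $T$ and $\varepsilon$ there is $\hat c>0$ such that, whenever $\|f\|_\infty\le T-C\varepsilon$, all limit points of $\PP(M_f(\chi)\le0)$ lie in
\[
\big[F(\hat c,f+C\varepsilon)-C\varepsilon,\ F(\hat c,f-C\varepsilon)+C\varepsilon\big].
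\]
Let $T\to\infty$ and $\varepsilon\to0$ along a sequence on which $\hat c$ converges to some $c_*\in[0,\infty]$. Then $\PP(M_f(\chi)\le0)\to F(c_*,f)$ for every $f$. The tightness from Step 1 forces $0<c_*<\infty$. This is \eqref{limit}, and $f\equiv-t$ gives the law of the maximum.
\end{proof}

\section{Proof of Lemma \ref{A}}\label{secA}

Let $\nu'$ denote the conditional law in \eqref{stable}. Its density with respect to $\nu_U$ is proportional to $\cZ_Q/\cZ_U$. Let $S$ be the set of vertices of $Q\setminus U$ adjacent to $U$. Then $\cZ_{Q\setminus S}=\cZ_U\cZ_{Q\setminus(S\cup U)}$, and the last factor does not involve the labels in $E(U)$. Remove the at most $4\ell$ vertices of $S$ one at a time. By \eqref{pin}, the ratio $\cZ_{Q\setminus S}/\cZ_Q$ varies by a factor of at most $(\Lambda/\lambda)^{2\ell}$ as the labels vary. Hence, for every mixture,
\begin{equation}\label{density}
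d\nu'/d\nu_U\le e^{C\ell}.
\end{equation}

\subsection{Potentials satisfying \eqref{sub}}

Normalize $V(0)=0$. Integrating $(sV')'=s(V''+V'/s)$ gives
\begin{equation}\label{mono}
c_-s/2\le V'(s)\le c_+s/2\quad(s\ge0),\qquad|V''|\le c_+ .
\end{equation}
Buchholz, Cotar and Schweiger \cite{BCS} showed that potentials satisfying \eqref{mono} can be decomposed into uniformly convex ones. We need H\"older control of the components as well, so we give a different construction.

\begin{lemma}\label{mix}
If \eqref{mono} holds and $V''$ is uniformly $\kappa$-H\"older, then $V$ is a mixture.
\end{lemma}

\begin{proof}
Let $b=c_-/8$, $P(s)=1+V(s)-bs^2$ and $\langle s\rangle=1+s^2$. Then $P\asymp\langle s\rangle$, $|P'|\asymp|s|$, $|P''|\le C$ and $P''(0)>0$. For a large integer $n$, the function $H=P^n$ therefore satisfies
\[
H''=nP^{n-2}\big((n-1)P'^2+PP''\big)\asymp\langle s\rangle^{n-1},
\]
and $|\log H''(s)-\log H''(s')|\le C|s-s'|^\kappa$ for $|s-s'|\le1$. If $\rho_0$ is the one-sided $1/n$-stable law, then
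\[
e^{-P}=\int_0^\infty e^{-\omega H}\rho_0(d\omega).
\]
The components $\omega H$ are convex, and it remains to cap their curvature. For $K$ large, define $H_\omega$ by
\[
H_\omega(0)=\omega,\qquad H_\omega'(0)=0,\qquad H_\omega''=\min(\omega H'',K),
\]
and let $e^{-\tilde P}=\int e^{-H_\omega}\rho_0(d\omega)$. The functions $H_\omega''$ are $\kappa$-H\"older with constant $CK$, and $\|H_\omega''-H_{\omega'}''\|_\infty\le K|\log(\omega/\omega')|$.

Fix $J=[s,s+1]$ with $s\ge0$. We have $H_\omega=\omega H$ on $J$ unless $\omega\langle s\rangle^{n-1}\ge cK$. In the latter case,
\[
\omega H\ge H_\omega\ge c'K\langle s\rangle\quad\text{on }J.
\]
Indeed, if $s\le2$ this follows from $H_\omega\ge\omega$, and if $s>2$ it follows from the bound $H_\omega''\ge c''K$ on $[s/2,s]$. The $C^{2,\kappa}(J)$ norm of $\omega H$ is at most $C\inf_J\omega H$, and the $C^{1,\kappa}(J)$ norm of $H_\omega'$ is at most $CK\langle s\rangle$. So for these $\omega$, both $e^{-\omega H}$ and $e^{-H_\omega}$ have $C^{2,\kappa}(J)$ norm at most $Ce^{-c'K\langle s\rangle/2}$. The same bound then holds for $e^{-\tilde P}-e^{-P}$.

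On the other hand, $e^P$ has $C^{2,\kappa}(J)$ norm at most $e^{C\langle s\rangle}$. Therefore $P-\tilde P\to0$ in $C^{2,\kappa}(J)$ as $K\to\infty$, uniformly in $J$. Fix $K$ so that $|(P-\tilde P)''|\le b$. The functions $W_\omega=bs^2+H_\omega+P-\tilde P$, shifted to vanish at $0$, have all the required properties, with $\rho$ a multiple of $e^{-\omega}\rho_0(d\omega)$.
\end{proof}

To prove stability we use the logarithmic Brunn-Minkowski inequality, which was conjectured in \cite{BLYZ}.

\begin{theorem}[\cite{OA}]\label{logBM}
Let $K,K'\subset\R^n$ be origin-symmetric convex bodies with support functions $h_K,h_{K'}$. Then the set
\[
\big\{x:\langle x,u\rangle\le\sqrt{h_K(u)h_{K'}(u)}\ \text{ for all }u\big\}
\]
has volume at least $\sqrt{|K||K'|}$.
\end{theorem}

For $r\in(0,\infty)^{E(U)}$, let $\Vol(r)$ be the volume of the symmetric polytope
\[
\{\phi\in\R^U:|\nabla\phi(e)|\le r_e\text{ for all }e\in E(U)\}.
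\]
Its support function at the linear form $\phi\mapsto\nabla\phi(e)$ is at most $r_e$. Theorem \ref{logBM} thus gives $\Vol(\sqrt{rr'})^2\ge\Vol(r)\Vol(r')$. In other words,
\begin{equation}\label{concave}
t\mapsto\log\Vol\big((e^{t_e})_e\big)\quad\text{is concave and nondecreasing.}
\end{equation}
The idea of exploiting log-concavity of auxiliary edge variables appears, for Gaussian mixtures, in \cite{BrS}.

\medskip
\begin{proof}[Proof of Lemma \ref{A}(i)]
Take the mixture of Lemma \ref{mix}, and write $e^{-W_\omega(s)}=\int_{|s|}^\infty W_\omega'(r)e^{-W_\omega(r)}dr$. This shows that $\nu_U$ can be sampled in two stages. First sample $r$ with density proportional to
\[
\Vol(r)\prod_eV'(r_e)e^{-V(r_e)}.
\]
Then sample the labels independently, with $\rho$-densities $k(r_e,\cdot)$, where
\[
k(r,\omega)=\frac{W_\omega'(r)}{V'(r)}\,e^{V(r)-W_\omega(r)} .
\]

We begin with the second stage. Under the probability measure $e^{V(r)-W_\omega(r)}\rho(d\omega)$, the variable $W'_\omega(r)$ has mean $V'(r)$ and variance $\E W_\omega''(r)-V''(r)\le C$. Also $W_\omega'/V'\le C$ and $|\partial_r\log k|\le C/r+|V'-W_\omega'|$. Hence $\int|\partial_rk|\,d\rho\le C(1+1/r)$. The total variation distance between $k(r,\cdot)$ and $k(r',\cdot)$ is therefore at most $C\delta(r,r')$, where
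\[
\delta(r,r')=\min\big(1,|r-r'|+|\log(r/r')|\big).
\]

We turn to the first stage. By \eqref{sub} and \eqref{mono}, the function $v(t)=V(e^t)$ satisfies $v\asymp v'\asymp v''\asymp e^{2t}$. We can thus choose $p\in(1,2)$ so close to $1$ that $vv''\ge(1-1/p)v'^2$, which means that $v^{1/p}$ is convex. Change variables to $z_e=V(r_e)^{1/p}$. Then $\log r_e$ is a concave function of $z_e$, so by \eqref{concave}, $\log\Vol$ is concave in $z$. The density $\varphi$ of $z$ is proportional to $\Vol\cdot\prod_ee^{-u(z_e)}$, where $u(z)=z^p-(p-1)\log z$.

For $0<z<z'$ with corresponding radii $r,r'$, we claim that
\[
u(z)+u(z')-2u\big(\tfrac{z+z'}2\big)\ge c\,\delta(r,r')^2.
\]
If $z'>2z$, the logarithmic term alone contributes at least $(p-1)\log(9/8)$. If $z'\le2z$, the claim follows from $u''\asymp z^{p-2}+z^{-2}$, $dr/dz\asymp z^{p/2-1}$ and $d\log r/dz\asymp z^{-1}$. Consequently, for vectors $z,z'$,
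\begin{equation}\label{mid}
\varphi\big(\tfrac{z+z'}2\big)^2\ge\varphi(z)\varphi(z')\exp\Big(c\sum_e\delta(r_e,r_e')^2\Big).
\end{equation}

Now let $F(\omega)$ be $1$-Lipschitz for $\sum_ed$, and put $G(z)=\E[F\mid z]$. For $\tau>0$,
\[
\tau\big(G(z)-G(z')\big)\le C\tau\sum_e\delta(r_e,r'_e)\le c\sum_e\delta(r_e,r_e')^2+C\tau^2\ell^2 .
\]
As in Maurey's argument \cite{Ma}, this bound, \eqref{mid} and the Pr\'ekopa-Leindler inequality give $\E e^{\tau G}\,\E e^{-\tau G}\le e^{C\tau^2\ell^2}$. By Jensen's inequality, $\E e^{\tau(G-\E G)}\le e^{C\tau^2\ell^2}$. The bounded differences inequality, applied conditionally on $z$, extends this to
\[
\E e^{\tau(F-\E F)}\le e^{C\tau^2\ell^2}.
\]
Combining this with \eqref{density} and Jensen's inequality,
\[
\tau\Big(\int F\,d\nu'-\int F\,d\nu_U\Big)\le C\ell+C\tau^2\ell^2 .
\]
Take $\tau=\ell^{-1/2}$. Kantorovich duality gives \eqref{stable} with $\eta=1/2$.
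\end{proof}

\subsection{Gaussian mixtures}

Here $W_\omega(s)=\omega s^2/2$, $d(\omega,\omega')=|\omega-\omega'|$, and the mixing measure is $e^{h\omega}\rho(d\omega)$. The argument is a quantitative version of the proof of generic uniqueness by Buchholz \cite{Bu}, who introduced the FKG inequality for these models.

\medskip
\begin{proof}[Proof of Lemma \ref{A}(ii)]
For $e,e'\in E(U)$, Gaussian calculus gives
\begin{align*}
\partial_e\partial_{e'}\log\cZ_U&=\tfrac12\Cov_{\mu_U^\omega}\big(\nabla\phi(e),\nabla\phi(e')\big)^2\ge0,\\
\partial_e\log(\cZ_Q/\cZ_U)&=\tfrac12\big(\Var_{\mu_U^\omega}\nabla\phi(e)-\Var_{\mu_Q^\omega}\nabla\phi(e)\big)\le0 .
\end{align*}
So $\nu_U$ satisfies the FKG inequality, and $\nu'$ has a decreasing density with respect to it. There is therefore a monotone coupling, and with $\Sigma=\sum_{e\in E(U)}\omega_e$,
\[
\mathcal T(\nu',\nu_U)\le\int\Sigma\,d\nu_U-\int\Sigma\,d\nu' .
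\]

Let $P_\ell(h)=\log\int\cZ_{U_\ell}e^{h\Sigma}\prod_e\rho(d\omega_e)$. Cut $U_{k\ell}$ into $k^2$ blocks by removing the vertices on the lines of the $\ell$-grid. Order these vertices so that each is adjacent to an earlier one or to the boundary. Then $1/4\le G\le1$ in each application of \eqref{pin}, so
\[
|P_{k\ell}-k^2P_\ell|\le Ck^2\ell,
\]
locally uniformly in $h$. Exchanging $k$ and $\ell$ shows that $P_\ell/\ell^2$ converges to a convex function $P$, the pressure, and that $|P_\ell-\ell^2P|\le C\ell$.

Suppose that for some $\gamma'\in(0,1]$ and $C<\infty$,
\begin{equation}\label{regular}
P(h+t)+P(h-t)-2P(h)\le Ct^{1+\gamma'},\qquad0<t\le1 .
\end{equation}
By Jensen's inequality and \eqref{density},
\[
t\int\Sigma\,d\nu_U\le P_\ell(h+t)-P_\ell(h),\qquad-t\int\Sigma\,d\nu'\le C\ell+P_\ell(h-t)-P_\ell(h).
\]
Adding these and taking $t=\ell^{-1/2}$ gives \eqref{stable} with $\eta=\gamma'/2$.

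Finally, let $\mathfrak m=P''$, a Radon measure. The left side of \eqref{regular} is at most $t\,\mathfrak m([h-t,h+t])$. If \eqref{regular} fails at $h$ for every $\gamma'$, then $\limsup_{t\to0}t^{-\gamma'}\mathfrak m([h-t,h+t])=\infty$ for every $\gamma'>0$. By the Vitali covering lemma, the set of such $h$ has zero $\gamma'$-dimensional Hausdorff measure for every $\gamma'>0$.
\end{proof}

\section{Proof of Lemma \ref{B}}\label{secB}

The response of $\phi^Q$ to the noise solves a linear parabolic equation with coefficients $W''(\nabla\phi^Q)$. We homogenize this equation with a polynomial rate, and then apply Gaussian concentration.

\subsection{Periodic coefficients}

Let $r\le L$ be powers of $2$ and put $\delta=r/L$. Consider coefficient fields $a\in[\lambda,\Lambda]$ on the torus $\mathbb T=(\R/L^2\Z)\times(\Z/L\Z)^2$. Norms refer to the product of Lebesgue and counting measure, which gives $\mathbb T$ mass $L^4$. For a periodic edge field $G$, each of the equations $\pm\partial_tv-\nabla\cdot a\nabla v=\nabla\cdot G$ has a unique periodic solution with spatial mean zero, and $\|\nabla v\|_2\le C\|G\|_2$.

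In particular, there is a unique $X(t,x)=x+\theta(t,x)\in\R^2$, with $\theta$ periodic of spatial mean zero, such that $\partial_tX+\nabla\cdot a\nabla X=0$. By Theorem \ref{nash}, with time reversed,
\begin{equation}\label{meyers}
\|\nabla X\|_2\le CL^2,\qquad\|\nabla X\|_q\le CL^{4/q}.
\end{equation}
Define
\[
\Gamma_{ik}(t,x)=\tfrac12\sum_{y\sim x}a(t,xy)\big(X_i(t,y)-X_i(t,x)\big)\big(X_k(t,y)-X_k(t,x)\big).
\]
Tile $\mathbb T$ by $\delta^{-4}$ \emph{cells} of side $r$ and duration $r^2$. For $b\in[\lambda,\Lambda]$, call $a$ \emph{$(b,\delta)$-regular} if the averages of $\theta_i/L$ and of $\Gamma_{ik}-b1_{\{i=k\}}$ over every cell are at most $\delta$ in absolute value.

\begin{lemma}\label{det}
Let $a$ be $(b,\delta)$-regular, let $Q$ be a box, and let $|f|\le1$ on $[0,L^2]\times Q$. Let $u$ and $\bar u$ solve
\begin{equation}\label{linear}
\partial_tu=\nabla\cdot a\nabla u+f,\qquad\partial_t\bar u=b\Delta\bar u+f
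\end{equation}
in $Q$, with zero initial and boundary values. Then $|u-\bar u|\le C\delta^cL^2$ on $[0,L^2]\times Q$.
\end{lemma}

\begin{proof}
Extend $f$ by zero to all times, and $u,\bar u$ by zero to negative times. By the maximum principle $|u|,|\bar u|\le L^2$, so we may assume that $\delta$ is small. On a cylinder $C_{R'}$, the function $u$ differs by at most $R'^2$ from a solution without source. Taking $R'=\sqrt{RL}$ in \eqref{nashb} gives, for $1\le R\le L$,
\begin{equation}\label{holder}
\osc_{C_R}u+\osc_{C_R}\bar u\le C(R/L)^{\gamma/2}L^2 .
\end{equation}

Next we bound $\theta$. Apply Theorem \ref{nash} to $X_i$ between the scales $L$ and $KL$. By periodicity,
\[
\osc\theta_i\le2L+CK^{-\gamma}(2KL+\osc\theta_i).
\]
Taking $K$ large gives $\osc\theta_i\le CL$. A second application shows that $X_i$ oscillates by at most $C\delta^\gamma L$ on each cell. Regularity of $a$ now yields
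\begin{equation}\label{theta}
\|\theta\|_\infty+\|\nabla X\|_\infty\le C\delta^\gamma L .
\end{equation}

Let $R=\delta^{\gamma/28}L$ and $k(t,y)=R^{-4}k_0(t/R^2,y/R)$, where $k_0$ is a smooth probability density supported in $[-1,1]^3$. Fix $(t_0,x_0)$ with $x_0$ at distance more than $3R$ from $Q^c$ in the maximum norm. Put $h(t,y)=k(t_0-t,x_0-y)$ and $\zeta(t,x)=h(t,X(t,x))$. By \eqref{theta}, $\zeta$ vanishes outside $Q$, so
\[
\int\sum_xu\,(\partial_t\zeta+\nabla\cdot a\nabla\zeta)\,dt=-\int\sum_xf\zeta\,dt.
\]
Expand $\zeta$ by Taylor's formula. The first order terms cancel by the equation for $X$, leaving
\[
\partial_t\zeta+\nabla\cdot a\nabla\zeta=(\partial_th)(t,X)+\sum_{i,k}\Gamma_{ik}(\partial_i\partial_kh)(t,X)+O\big(R^{-7}|\nabla X|^3\big)
\]
in a neighborhood of the support of $\zeta$. We simplify the resulting identity in three steps.
\begin{itemize}
\item Drop the remainder, and evaluate $h$ and its derivatives at $x$ instead of $X$. By \eqref{meyers} and \eqref{theta}, the error is at most $C\delta^\gamma(L/R)^7$.
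\item Replace $\Gamma_{ik}$ by $b1_{\{i=k\}}$. By \eqref{holder}, $u\,\partial_i\partial_kh$ oscillates by at most $CL^2R^{-6}(\delta^{\gamma/2}+r/R)$ on each cell. Since $\|\Gamma\|_1\le CL^4$ and $a$ is regular, the error is at most $C\delta^{\gamma/2}(L/R)^7$.
\item Replace the continuum Laplacian of $h$ by the discrete one. The error is at most $CL^2R^{-3}\le C\delta(L/R)^3$.
\end{itemize}
The total error is at most $C\delta^{\gamma/4}$. Thus the convolution $v=(u-\bar u)*k$ satisfies $|\partial_tv-b\Delta v|\le C\delta^{\gamma/4}$ at all such $(t_0,x_0)$. For the remaining $x_0$, \eqref{holder} gives $|v|\le C\delta^cL^2$. Also $v=0$ for $t\le-R^2$. By the maximum principle, $|v|\le C\delta^cL^2$ up to time $L^2$. One more use of \eqref{holder} transfers this bound to $u-\bar u$.
\end{proof}

The next lemma estimates the sensitivity of $X$ to the coefficients, in the spirit of \cite{GO}. Put $\varsigma=\frac12-\frac1q>0$, and let $\ell\le r$ be a power of $2$. A \emph{column} is a set $(\R/L^2\Z)\times E(U)$, with $U$ a block of the $\ell$-grid.

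\begin{lemma}\label{rand}
Let $\tilde a$ be a random coefficient field on $\mathbb T$ that equals $\lambda$ on the lines of the $\ell$-grid and has independent columns. Assume that its law is invariant under translations by $\ell^2\Z\times\ell\Z^2$ and under the lattice symmetries fixing the origin. Then there is $b\in[\lambda,\Lambda]$, depending only on this law, such that outside an event of probability
\[
C\delta^{-4}\exp\big(-c\delta^{10}(L/\ell)^{4\varsigma}\big),
\]
every $a$ with $\|a-\tilde a\|_1\le c\delta^{5/\varsigma}L^4$ is $(b,\delta)$-regular.
\end{lemma}

\begin{proof}
Let $F$ be the average of $\theta_i/L$ or of $\Gamma_{ik}$ over a cell. By translation invariance, $\E F(\tilde a)$ is the expected average over all of $\mathbb T$. This is $0$ in the first case and, by symmetry, $b1_{\{i=k\}}$ in the second, where
\[
b=L^{-4}\,\E\int\sum_e\tilde a(\nabla X_1)^2dt.
\]
Jensen's inequality gives $b\ge\lambda$. Testing the equation for $X_1$ with $\theta_1$ shows that $\nabla X_1$ is $\tilde a$-orthogonal to $\nabla\theta_1$, which gives $b\le\Lambda$.

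Now take two fields $a,a'$, with corresponding maps $X,X'$. The difference $w=X'-X$ satisfies
\begin{align}
-\partial_tw-\nabla\cdot a'\nabla w&=\nabla\cdot\big((a'-a)\nabla X\big),\label{w1}\\
-\partial_tw-\nabla\cdot a\nabla w&=\nabla\cdot\big((a'-a)\nabla X'\big).\label{w2}
\end{align}
If $F$ is an average of $\Gamma_{ik}$, then $F=\int\sum_e\varpi a\nabla X_i\nabla X_k\,dt$ for a deterministic weight $0\le\varpi\le r^{-4}$, and
\begin{multline}\label{diff}
F(a')-F(a)=\int\sum_e\varpi a\big(\nabla X_i\nabla w_k+\nabla X_k\nabla w_i\big)dt\\
+\int\sum_e\varpi\big(a\nabla w_i\nabla w_k+(a'-a)\nabla X_i'\nabla X_k'\big)dt.
\end{multline}
The first integral has the form $\int\sum_eG\cdot\nabla w\,dt$, where $G$ depends only on $a$ and $\|G\|_2\le Cr^{-4}L^2$. If $F$ is an average of $\theta_i/L$, then by the Poincar\'e inequality the whole difference $F(a')-F(a)$ has this form, with the same bound on $G$.

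Suppose first that $\|a'-a\|_1\le\tau L^4$, with $\tau\le1$. By H\"older's inequality and \eqref{meyers}, both $(a'-a)\nabla X$ and $(a'-a)\nabla X'$ have $L^2$ norm at most $C\tau^\varsigma L^2$. By \eqref{w1}, so does $\nabla w$. Hence
\begin{equation}\label{pert}
|F(a')-F(a)|\le C\delta^{-4}\tau^\varsigma .
\end{equation}

Suppose next that $a'$ differs from $a$ only in column $j$. Let $\cE_j$ be the squared $L^2$ norm of $\nabla X$ on that column. By \eqref{meyers},
\[
\sum_j\cE_j\le CL^4,\qquad\max_j\cE_j\le CL^4(\ell/L)^{4\varsigma}.
\]
By \eqref{w1}, $\|\nabla w\|_2^2\le C\cE_j$, so the squared norm of $\nabla X'$ on the column is also at most $C\cE_j$. The second integral in \eqref{diff} is thus at most $Cr^{-4}\cE_j$.

For the linear term, let $v$ solve $\partial_tv-\nabla\cdot a\nabla v=\nabla\cdot G$ componentwise. This function depends on neither $j$ nor $a'$. By \eqref{w2},
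\[
\Big|\int\sum_eG\cdot\nabla w\,dt\Big|=\Big|\int\sum_e(a'-a)\nabla v\cdot\nabla X'\,dt\Big|\le C\|\nabla v\|_{L^2(\text{column }j)}\,\cE_j^{1/2}.
\]
Since $\|\nabla v\|_2\le Cr^{-4}L^2$, we conclude that for every $a$,
\[
\sum_j\sup_{a'}|F(a')-F(a)|^2\le Cr^{-8}L^4\max_j\cE_j\le C\delta^{-8}(\ell/L)^{4\varsigma},
\]
where the $j$th supremum is over all changes in column $j$.

A function of independent variables for which this sum is always at most $v_0$ deviates from its mean by more than $t$ with probability at most $2e^{-t^2/2v_0}$ \cite[Theorem 6.7]{BLM}. Apply this with $t=\delta/2$, take a union bound over the cells, and use \eqref{pert}.
\end{proof}

\subsection{The linearized dynamics}

\begin{lemma}\label{hom}
There are $\bar a\in[\lambda,\Lambda]$ and $c_2>0$ with the following property. Let $L$ be a power of $2$, let $Q\subset Q'$ be boxes with $Q$ of diameter at most $L/2$, and let $\omega\sim\nu_{Q'}$. Put
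\[
a(t,e)=W''_{\omega_e}\big(\nabla\phi^Q_{-t}(e)\big),\qquad t\ge0,\ e\in E(Q).
\]
With probability at least $1-Ce^{-L^{c_2}}$, for all bounded $f$, the solutions of \eqref{linear} with $b=\bar a$ satisfy
\[
\|u-\bar u\|_{L^2([0,L^2]\times Q)}\le CL^{4-c_2}\|f\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the largest power of $2$ not exceeding $\sqrt L$. Apply Lemma \ref{blocks} to the blocks of the $\ell$-grid that are contained in $Q$, keeping the coupling independent of $B$. Let $M$ be the supremum in \eqref{sup}. Outside an event of probability $Ce^{-L^c}$,
\begin{equation}\label{good}
\mathcal C\le CL^2\ell^{-\eta},\qquad M\le\ell^{\eta/4}.
\end{equation}

Divide $[-L^2,0]$ into intervals $J$ of length $\ell^2$. For each such $J$ and each of our blocks $U$, let $\tilde\phi$ solve \eqref{SDE} on $J\times U$, with the labels $\omega'$, the same noise, and zero initial and boundary values. Put $\tilde a(t,e)=W''_{\omega'_e}(\nabla\tilde\phi_{-t}(e))$ on $E(U)$. Fill the other columns of $\mathbb T$ with independent copies, and put $\tilde a=\lambda$ on the grid lines. Then $\tilde a$ satisfies the hypotheses of Lemma \ref{rand}, and its law depends only on $L$. Call the resulting constant $b_L$. Extend $a$ from $[0,L^2)\times E(Q)$ to $\mathbb T$ by setting $a=\tilde a$ elsewhere.

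On $J\times U$, the difference $w=\phi^Q-\tilde\phi$ solves
\[
\partial_tw=\nabla\cdot(\hat a\nabla w+G),\qquad\lambda\le\hat a\le\Lambda,\quad|G(e)|\le2Md(\omega_e,\omega_e').
\]
Its initial and boundary values are bounded by $M$. Multiplying by $w$ and summing by parts over $U$, with at most $4\ell$ boundary terms, gives
\[
\int_J\sum_{e\in E(U)}(\nabla w)^2dt\le CM^2\ell^2\Big(\ell+\sum_{e\in E(U)}d(\omega_e,\omega'_e)\Big).
\]
On the event \eqref{good}, the sum of these integrals over $J$ and $U$ is at most $CL^4\ell^{-\eta/2}$. On $E(U)$ we have $|a-\tilde a|\le d(\omega_e,\omega'_e)+\Lambda|\nabla w|^\kappa$, and at most $CL^2/\ell$ edges of $E(Q)$ lie in none of our blocks. Therefore
\[
\|a-\tilde a\|_1\le CL^4\ell^{-\kappa\eta/4}.
\]
Choose $r$ so that $\delta\asymp L^{-\varepsilon}$, with $\varepsilon>0$ small. By Lemmas \ref{rand} and \ref{det}, with probability at least $1-Ce^{-L^c}$, the solutions of \eqref{linear} with $b=b_L$ satisfy
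\begin{equation}\label{bL}
\sup_{[0,L^2]\times Q}|u-\bar u|\le CL^{2-c}\|f\|_\infty\qquad\text{for all }f.
\end{equation}

It remains to replace $b_L$ by a fixed constant. Take $Q=Q'=U_{L/2}$, and let $f$ be the principal Dirichlet eigenfunction of $-\Delta$, with maximum $1$ and eigenvalue $\mu\asymp L^{-2}$. Then $\bar u=f\,(1-e^{-b\mu t})/b\mu$. At time $L^2$ and at the center of $Q$, its derivative in $b$ is at most $-cL^2$. For large $L$, with positive probability \eqref{bL} holds for this $Q$ at both scales $L$ and $2L$, with the same $u$. Hence $|b_L-b_{2L}|\le CL^{-c}$. So $b_L$ converges to some $\bar a$, and $|b_L-\bar a|\le CL^{-c}$.

Finally, for general $Q$ and $f$, expansion in eigenfunctions shows that changing $b$ from $b_L$ to $\bar a$ changes $\bar u$ by at most $CL^2|b_L-\bar a|\,\|f\|_2$ in $L^2$. Together with \eqref{bL}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{B}]
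For bounded $k$ the claim follows from Lemma \ref{BL}. Let $R=2^{k-1}$ be large, and put
\[
Q^1=D_N\cap Q_R(x),\qquad Q^2=D_N\cap Q_{2R}(x).
\]
Let $L$ be a power of $2$ comparable to $R\log R$, and let $n=R^{1-\varepsilon}$ with $\varepsilon=\min(c_2,1)/20$. Let $f$ be the uniform probability density on $[0,n^2]\times(x+[-n,n]^2)$, so that $\|f\|_\infty\le n^{-4}$ and $\|f\|_2\le n^{-2}$. For $Q\in\{Q^1,Q^2\}$ define
\[
Y^Q=\int_0^\infty\sum_yf(t,y)\big(\phi^Q_{-t}(y)-\psi^Q_{-t}(y)\big)dt .
\]

Given $\omega$, the variable $Y^Q$ has mean zero, because all potentials are even. Linearize \eqref{SDE} and pass to the adjoint equation. This shows that the Malliavin derivative of $Y^Q$ with respect to the noise at $(-t,y)$ is $\sqrt2\,(u-\bar u)(t,y)$, with $u,\bar u$ as in Lemma \ref{hom}. Pisier's inequality \cite[Theorem 2.2]{Pi}, applied conditionally on $\omega$, gives
\begin{equation}\label{pisier}
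\E e^{\tau Y^Q}\le\E\exp\big(C\tau^2\|u-\bar u\|^2_{L^2([0,\infty)\times Q)}\big),\qquad\tau\in\R.
\end{equation}

By the Poincar\'e inequality in $Q$,
\[
\frac d{dt}\|u(t)\|_{\ell^2}\le-cR^{-2}\|u(t)\|_{\ell^2}+\|f(t)\|_{\ell^2},
\]
and the same holds for $\bar u$. The norm in \eqref{pisier} is therefore always at most $CR^2\|f\|_2\le CR^{2\varepsilon}$, and times $t\ge L^2$ contribute at most $C/R$ to it. By Lemma \ref{hom}, outside an event of probability $Ce^{-L^{c_2}}$, it is at most
\[
CL^{4-c_2}n^{-4}+C/R\le CR^{-\varepsilon}.
\]
Taking $\tau=\pm R^\varepsilon$ in \eqref{pisier} yields
\begin{equation}\label{avg}
\E\exp\big(R^\varepsilon|Y^Q|\big)\le C+C\exp\big(CR^{6\varepsilon}-L^{c_2}\big)\le C.
\end{equation}

We now pass from averages to point values. The functions $\phi^{Q^2}-\phi^{Q^1}$ and $\psi^{Q^2}-\psi^{Q^1}$ vanish outside $D_N$. In $Q^1$ they solve equations of the form $\partial_tw=\nabla\cdot\hat a\nabla w$ with $\lambda\le\hat a\le\Lambda$, since the noise cancels. By \eqref{nashb},
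\[
\big|I_k(x)-(Y^{Q^2}-Y^{Q^1})\big|\le CR^{-\varepsilon\gamma}M,
\]
where $M$ is the supremum of the absolute values of the four fields during $[-R^2,0]$. Combining this with \eqref{sup} and \eqref{avg}, we get
\[
\E\exp\big(R^{\varepsilon\gamma/2}|I_k(x)|\big)\le C .
\]
The lemma follows with $c_1=\varepsilon\gamma/4$.
\end{proof}

\end{document}
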